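\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MinA}{MinA}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathrm{II}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title[Compactness in positive scalar curvature]{Min-max along the Ricci flow and compactness of three-spheres with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for three-spheres with uniformly positive scalar curvature, bounded volume and no closed minimal surface of small area. No symmetry or closeness to a model is assumed. Each such sphere carries an essentially canonical probability measure of bounded density. Outside a set whose measure and weighted boundary area are at most $\epsilon$, the metric is $(1+\epsilon)$-bi-Lipschitz to a domain in one of finitely many smooth manifolds. The proof uses a min-max invariant which decreases at rate at most $16\pi$ along the Ricci flow, even when stable spheres and singularities appear. We also show that an early singularity can separate two regular regions only if the initial metric contains a small stable minimal sphere.
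\end{abstract}

\maketitle

\section*{}

Marques and Neves \cite{MN} showed that the min-max width of a three-sphere with positive Ricci curvature decreases at rate at most $16\pi$ under the Ricci flow. Their argument needs a flow without stable minimal spheres and without singularities before extinction. Song \cite{Song} proved that both requirements can fail when only the scalar curvature $R$ is positive, even if the initial metric has no stable minimal sphere: it is enough to attach a thin hook. He asked how much of the method survives in that generality. The usual width is not the right quantity there, since it is unbounded among metrics with $R\geq6$ \cite{Mon}. This leaves two questions.

\medskip
\textbf{Q1:} Is there a min-max invariant that can be followed along the Ricci flow, through stable spheres and singularities, when only $R>0$ is assumed?

\textbf{Q2:} Suppose that the initial metric has no small minimal surface. Is there a definite part of the manifold on which the flow, and through it the initial metric, is under uniform control?
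\medskip

The second question is a form of the compactness problem of Gromov and Sormani \cite{Sor}. That problem asks for a convergence theory under a lower bound on $R$, upper bounds on volume and diameter, and a lower bound on $\MinA$, the least area of a closed embedded minimal surface. Let
$$\mathcal P(A,V)=\{g \text{ on } S^3 \,:\, R\geq 6,\ \operatorname{vol}\leq V,\ \MinA\geq A\}.$$
We use the singular Ricci flow of Kleiner and Lott \cite{KL1} starting at $g$. The trajectory of a point in this flow is its \emph{worldline}. A point $(y,t)$ is \emph{$b$-regular} if the ball $B(y,t,b)$ is relatively compact, has volume at least $b^4$, and its worldlines exist on $[t-b^2,t]$ with $|\Rm|\leq b^{-2}$. The \emph{measure of} $(y,t)$ is its conjugate heat kernel measure at time $0$, a probability measure on $S^3$. Our main theorem answers \textbf{Q2}.

\begin{theo}\label{main}
Given $A,V>0$, there are $b_0,\Lambda>0$ such that for every $g\in\mathcal P(A,V)$ the flow has a $b_0$-regular point. Its measure $\nu=K\,dV_g$ satisfies $0<K\leq\Lambda$ and has the following properties.
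\begin{enumerate}
\item Every smooth domain $E$ satisfies $\nu(E)(1-\nu(E))\leq 2\int_{\partial E}K$.
\item For every $\epsilon>0$ there are a compact domain $\Omega\subset S^3$ with piecewise smooth boundary and a time $t\leq \epsilon$ such that
$$\nu(S^3\setminus\Omega)+\int_{\partial\Omega}K\leq\epsilon,\qquad e^{-\epsilon}g\leq g(t)\leq e^{\epsilon}g\ \text{ on }\Omega.$$
The worldlines of $\Omega$ exist on $[0,t]$ and end at $b$-regular points, where $b>0$ depends only on $A,V,\epsilon$.
\item If $\nu'$ is the measure of any $b'$-regular point, then $\nu'(\{K<c\})\leq\epsilon$ for a constant $c=c(A,V,b',\epsilon)>0$. In particular, a ball of radius $r$ in $(S^3,g)$ with $|\Rm|\leq r^{-2}$ and volume at least $r^4$ has $\nu$-measure at least $c(A,V,r)>0$.
\end{enumerate}
\end{theo}

By (1) the part of $S^3$ carrying $\nu$ is uniformly connected, and by the bound on $K$ it has definite volume. By (3) it does not depend on the base point, and it includes every region of bounded geometry. Among sets of small perimeter, $\nu$ neglects exactly those which can be shrunk to nothing through sets of small perimeter, as hooks can (Remark \ref{hooks}). Item (2) gives a finiteness theorem.

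\begin{coro}\label{finite}
Given $A,V,\epsilon>0$, there are finitely many compact Riemannian three-manifolds with boundary, all with $R\geq6$, such that the following holds. Every $g\in\mathcal P(A,V)$ has a domain $\Omega$ with $\nu(S^3\setminus\Omega)+\int_{\partial\Omega}K\leq\epsilon$ which is $(1+\epsilon)$-bi-Lipschitz to a domain in one of them.
\end{coro}

Here bi-Lipschitz refers to the metric tensors. The compactness theorems under a $\MinA$ bound that we know of require a special form of the metric, such as rotational symmetry \cite{PTW} or a warped product \cite{TW}. Other results concern metrics close to an extremal case: almost Euclidean entropy \cite{LNN}, small mass \cite{DS}, or an almost extremal sphere with positive sectional curvature \cite{BM} or rotational symmetry \cite{SS}. Bamler's compactness theory \cite{Bam2} gives limits of Ricci flows, but no control of the initial metrics. The idea of discarding a set with small boundary is due to Dong and Song \cite{DS}; the wells of \cite{Sw} and the drawstrings of \cite{KX} show why one should expect to discard something.

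Theorem \ref{main} is not the Gromov--Sormani conjecture as stated in \cite{Sor}. We treat $S^3$ with uniformly positive scalar curvature, we measure errors with the weight $K$, and we make no claim about intrinsic flat convergence of the whole manifold.

The existence of a regular point comes from an answer to \textbf{Q1}. We define a width $w$ by means of \emph{tangles}, a notion borrowed from graph theory \cite{RS}. It is close in spirit to the waist with connected fibers studied in \cite{LM} (see Theorem \ref{minmax} and Section \ref{sec:flow}).

\begin{theo}\label{width}
For a dense set of metrics on $S^3$, $w$ is the area of a connected minimal surface of index one. For all metrics, $w\geq\MinA$. If $R_g>0$, $\omega>0$ and the surgeries are fine enough, then the Ricci flow with surgery starting at $g$ satisfies
$$w(g(t))\geq w(g)-16\pi t$$
as long as the right-hand side is at least $\omega$.
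\end{theo}

Item (3) of Theorem \ref{main} rests on a positive counterpart to Song's examples (see Proposition \ref{cut}).

\begin{theo}\label{stable}
For every $b>0$ there is $T>0$ with the following property. Let $g$ be a metric on $S^3$ with $R\geq6$. Suppose that the conjugate heat kernels of two $b$-regular points are carried by different components of a compact time slice at a time $t\leq T$. Then $(S^3,g)$ contains a stable minimal sphere of area at most $8\pi t$.
\end{theo}

Section 1 collects the results we quote. Section 2 develops the min-max theory of tangles, and Section 3 follows $w$ through surgeries. Section 4 goes back from a regular point to time zero. Section 5 proves Theorem \ref{stable} and completes the proof of Theorem \ref{main}.

\section{Preliminaries}

We write $|\cdot|$ for volume or area. Surfaces are closed and embedded.

\subsection{Ricci flow with surgery}

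Let $g$ be a metric on $S^3$ with $R\geq6$. We normalize $g$ by scaling, run the Ricci flow with surgery \cite{P2,KL}, scale back, and call the result $(M_t,g(t))$. A statement holds for \emph{fine} flows if it holds once the cutoff parameter is small enough, depending on $g$ and on the constants in the statement. The components of $M_t$ are three-spheres, the volume does not increase, $R\geq6$, and the flow is extinct by time $1/4$. The Hamilton--Ivey estimate gives
\begin{equation}\label{HI}
|\Rm|\leq C(R+t^{-1}).
\end{equation}

Given $Q$ and $\delta$, a fine flow has the following structure at times $t$ just before a surgery time $T$. There are disjoint $\delta$-necks in $M_t$ on which $R\geq Q$. After removing their middle halves, each remaining piece is either kept or discarded. On the kept pieces $g(t)$ converges smoothly as $t\to T$, and their union then embeds isometrically in $M_T$. On a discarded piece $R\geq Q$, and capping off its necks embeds it in a three-sphere with $R\geq Q/2$.

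At a point with a canonical neighborhood, $|\nabla R|\leq CR^{3/2}$ and $|\partial_tR|\leq CR^2$. We also use a standard fact, which holds because a minimizing segment cannot cross a neck twice.
\begin{enumerate}[label=(N)]
\item If a minimizing segment in a three-sphere passes through a point $z$ with a canonical neighborhood, and $R$ is much smaller at its endpoints than at $z$, then $z$ is the center of a neck whose central sphere separates the endpoints.
\end{enumerate}

A point $x$ of a Riemannian three-manifold is \emph{$v$-thick} if $|B(x,r)|\geq vr^3$ for every $r\leq1$ such that $\sec\geq-r^{-2}$ on $B(x,r)$. The next statement packages Perelman's long-time estimates \cite[6.3, 6.8, 7.3]{P2}; see \cite[\S3]{Bam1} for a treatment with no assumption on the sign of $R$.

\begin{prop}\label{perel}
Given $v,t_1,L>0$ there is $\mu_0$, and given also $\mu$ there is $b>0$, such that the following holds for fine flows. Let $t\geq t_1$, let $x\in M_t$ be $v$-thick, and let $y\in B(x,t,L)$. Then $R(x)\leq\mu_0$. If $R(y)\geq\mu_0$, then $y$ has a canonical neighborhood. If $R(y)\leq\mu$, then $y$ is $b$-regular.
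\end{prop}

\begin{proof}
By 7.3 and 6.8 of \cite{P2}, $x$ is regular at a scale depending only on $v$ and $t_1$. By 6.3(b), the points of $B(x,t,L+1)$ with $R\geq\mu_0$ have canonical neighborhoods.

Now let $R(y)\leq\mu$, where we may assume $\mu\geq\mu_0$. On a minimizing segment from $x$ to $y$, let $z$ be the last point with $R=2\mu$. If there is none, or if its canonical neighborhood is the whole component, let $z=x$. By the gradient estimate for $R$ and (\ref{HI}), the curvature is bounded on a tube of definite radius around the segment from $z$ to $y$. A ball of definite size around $z$ has definite volume, since $z$ is $x$ or lies in a neck or a cap. Volume comparison carries this bound to $y$, and 6.8 of \cite{P2} makes $y$ regular.
\end{proof}

\subsection{Singular Ricci flow and its heat kernel}

As the cutoff parameter tends to zero, the flows subconverge to a singular Ricci flow $\M$, smoothly on the sets $\{R\leq Q\}$ \cite{KL1}. The function $R$ is proper on $\M$, and points where it exceeds a threshold depending on $g$ have canonical neighborhoods. A time $t$ is \emph{smooth} if the slice $\M_t$ is compact. Almost every time is smooth \cite{KL2}. Estimate (\ref{HI}) holds on $\M$, and Proposition \ref{perel} holds at smooth times, by passing to the limit.

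Lai \cite[\S5]{Lai} constructed the conjugate heat kernel $K=(4\pi\tau)^{-3/2}e^{-f}$ of a point $(x_0,t_0)\in\M$, where $\tau=t_0-t$. The measures $\nu_t=K\,dV_{g(t)}$ have mass one. For every $m$, $KR^m$ is bounded away from $(x_0,t_0)$. Where $K>0$, Perelman's Harnack inequality holds:
\begin{equation}\label{harnack}
\tau(2\Delta f-|\nabla f|^2+R)+f-3\leq0 .
\end{equation}
Put $\Box=\partial_t-\Delta$. If $\psi$, $|\nabla\psi|$ and $\Box\psi$ are bounded by a power of $R$, then
\begin{equation}\label{dual}
\int\psi\,d\nu_t-\int\psi\,d\nu_s=\int_s^t\!\!\int\Box\psi\,d\nu .
\end{equation}
To see this, multiply $\psi$ by a cutoff function of $R/Q$ and let $Q\to\infty$; the errors vanish by the decay of $K$. In particular such functions obey the maximum principle.

\subsection{Min-max theory}

Let $h$ be a metric on $N\cong S^3$. \emph{Sets} are sets of finite perimeter $P$, up to null sets, with the distance $|E\triangle F|$. We will use
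$$P(E\cap F)+P(E\cup F)\leq P(E)+P(F),\qquad P(E\setminus F)+P(F\setminus E)\leq P(E)+P(F).$$
Let $c(E,F)$ be the infimum of $\sup_sP(E_s)$ over continuous paths $E_s$ from $E$ to $F$. A \emph{configuration} is a disjoint union of connected minimal surfaces of total index at most one. The metric is \emph{nondegenerate} if no minimal surface has a nonzero Jacobi field. Bumpy metrics are nondegenerate and dense \cite{Wh1}.

\begin{enumerate}[label=(F\arabic*)]
\item Given $\eta$ and a bound on the perimeters, two sufficiently close sets $E,F$ are joined by a path which is continuous in the mass norm and satisfies $P\leq\max(P(E),P(F))+\eta$. See \cite[\S5]{Zh1} and \cite[\S14]{MN2}. So paths can be made mass continuous at an arbitrarily small cost.
\item If $h$ is bumpy and $c(E,F)>\max(P(E),P(F))$, then $c(E,F)$ is the area of a configuration, counted with multiplicity one \cite[Theorem 4.1]{Zh2}.
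\item Along converging metrics, minimal surfaces of bounded area and index subconverge to a minimal surface, possibly with multiplicity \cite{Sh}. If the limit metric is nondegenerate, the convergence is smooth with multiplicity one. So a nondegenerate metric has finitely many configurations below any given area, and those of nearby metrics are their perturbations.
\item A local minimizer of $P$ is bounded by a stable minimal surface. A set bounded by a strictly stable minimal surface is a local minimizer \cite{Wh2,IM}.
\end{enumerate}

Let $\Sigma$ be a connected minimal surface of genus $\gamma$, with unit normal $n$ and Gauss curvature $\kappa$, and let $q=|\II|^2+\Ric(n,n)$. If $\Sigma$ has index one, then $\int_\Sigma q\leq8\pi\lfloor(\gamma+3)/2\rfloor$ \cite[Appendix]{MN}. The Gauss equation gives $R+|\II|^2=2q+2\kappa$ and $R-\Ric(n,n)=q+2\kappa$. Hence
\begin{equation}\label{hersch}
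\int_\Sigma (R+|\II|^2)\leq32\pi,\qquad\int_\Sigma (R-\Ric(n,n))\leq16\pi .
\end{equation}
If $\Sigma$ is stable and $R>0$, then $\Sigma$ is a sphere and the second integral is at most $8\pi$.

Finally, every point of a compact stable minimal surface with nonempty boundary, contained in $\{R\geq\rho^{-2}\}$, is within intrinsic distance $6\rho$ of the boundary \cite{SY}. Of two disjoint domains in a surface of index at most one, one is stable. So a connected surface of index at most one cannot cross a long neck, and it has intrinsic diameter at most $6$ if $R\geq5$.

\section{Tangles and connected min-max surfaces}

\subsection{Tangles}

\begin{definition}
A \emph{tangle of order $\theta$} on a closed Riemannian manifold labels each set of perimeter less than $\theta$ as \emph{small} or \emph{big}, in such a way that:
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item a set and its complement have different labels;
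\item a labelled subset of a small set is small;
\item if $E,F$ are small and $P(E)+P(F)<\theta$, then $E\cup F$ is small;
\item the label is locally constant on $\{P\leq\theta'\}$ for every $\theta'<\theta$.
\end{enumerate}
The width $w(h)$ is the supremum of the orders of tangles.
\end{definition}

The empty set is small, and two big sets are never disjoint. For small $\theta$, the isoperimetric inequality shows that labelling by volume is a tangle. Thus $0<w\leq c(\varnothing,N)$. If $h'\geq\lambda h$, then a tangle of order $\theta$ for $h$ restricts to one of order $\lambda\theta$ for $h'$. So $w$ is monotone and locally Lipschitz in the metric. On a disconnected manifold exactly one component is big, and $w$ is the largest width of a component.

\begin{lemma}\label{descent}
For every set $E$ and $\eta>0$ there is a local minimizer $E'$ with $P(E')\leq P(E)$ and $c(E,E')<P(E)+\eta$. If $h$ is nondegenerate, distinct local minimizers satisfy $c(E,F)>\max(P(E),P(F))$.
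\end{lemma}

\begin{proof}
By (F1), the sets $F$ with $c(E,F)<P(E)+\eta$ form an open and closed subset of the compact space $\{P\leq P(E)\}$. Let $E'$ minimize $P$ on it. If $h$ is nondegenerate, there are finitely many local minimizers below any level, so they are strict. The minimum of $P$ on a small sphere around $E$ then exceeds $P(E)$.
\end{proof}

Call $h$ \emph{generic} if it is bumpy and distinct configurations of area at most $w(h)+1$ have distinct areas. Generic metrics are dense. Indeed, near a bumpy metric only finitely many connected surfaces are involved, and local conformal changes vary their areas independently.

For generic $h$, a tangle is determined by the labels of finitely many local minimizers, by Lemma \ref{descent}. So a sequence of tangles of increasing orders has a subsequence of mutually compatible ones. Hence there is a tangle of order $w(h)$, and every tangle extends to a \emph{maximal} one, meaning one that cannot be extended to a larger order.

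\subsection{The min-max theorem}

\begin{theo}\label{minmax}
Let $h$ be a generic metric on $N\cong S^3$, and fix a maximal tangle of order $\theta$. There is a connected minimal surface $\Sigma$ of index one and area $\theta$ such that
\begin{equation}\label{density}
|\Sigma\cap B|\leq2P(B)\quad\text{for every small open set }B.
\end{equation}
\end{theo}

\begin{proof}
Let $\LL$ be the finite set of local minimizers with $P\leq\theta+1$.

\textbf{Step 1.} \emph{There are a small $E\in\LL$ and a big $F\in\LL$ with $c(E,F)=\theta$.}

Suppose not. We will extend the tangle. Each connected stable minimal surface of area less than $\theta$ has a small side. At most one such surface has area equal to $\theta$. One of its sides contains no big set, and we call this its small side. The small sides of two disjoint surfaces cannot cover $N$, so they are nested or disjoint. Hence, for a disjoint family $\mathcal F$ of these surfaces, the complement of the small sides is a single component $U(\mathcal F)$ of $N\setminus\bigcup\mathcal F$. It decreases as $\mathcal F$ grows.

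Declare $E\in\LL$ with $P(E)\leq\theta$ to be big when
\begin{equation}\label{rule}
E\supset U(\mathcal F),
\end{equation}
where $\mathcal F$ is any disjoint family containing the components of $\partial E$. The choice of $\mathcal F$ does not matter. By (T2) and (T3), this rule agrees with the tangle when $P(E)<\theta$.

Choose $\epsilon\in(0,1)$ so that none of the numbers $P(E)$, $P(E)+P(F)$, $c(E,F)$ with $E,F\in\LL$ lies in $(\theta,\theta+\epsilon)$. Give a set $G$ with $P(G)<\theta+\epsilon$ the label of any $E\in\LL$ with $c(G,E)<\theta+\epsilon$. Such an $E$ exists by Lemma \ref{descent}. Two different choices $E,F$ satisfy $c(E,F)\leq\theta$. They therefore have perimeter less than $\theta$, and have the same label by (T4) or by our assumption. The new labels extend the old ones and satisfy (T1) and, by (F1), (T4).

Suppose that (T2) fails. Then for some $\theta'<\theta+\epsilon$ there are a big $E$ and a small $F\supset E$, both with $P\leq\theta'$. By (T4) we can take such a pair minimizing $P(E)+P(F)$. If $E'$ is close to $E$ and $P(E')<P(E)$, then $P(E'\cap F)<P(E)$ or $P(E'\cup F)<P(F)$. So $(E'\cap F,F)$ or $(E,E'\cup F)$ is a better pair. Hence $E\in\LL$, and by taking complements $F\in\LL$. By the maximum principle, the components of $\partial E$ and $\partial F$ are equal or disjoint. This contradicts (\ref{rule}).

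Suppose that (T3) fails, and take small $E,F$ with big union minimizing $P(E)+P(F)$. Either $P(E\setminus F)\leq P(E)$ or $P(F\setminus E)\leq P(F)$, so by (T2) we may assume that $E$ and $F$ are disjoint. By minimality and (T4), both lie in $\LL$. Their boundary components are again equal or disjoint, so $E\cup F\in\LL$ by (F4). This contradicts (\ref{rule}). We have extended a maximal tangle, which is absurd.

\textbf{Step 2.} By (F2) there is a configuration $\Gamma$ of area $\theta$, and it is unique. Let $S$ be a component of $\Gamma$, and let $X$ be a side of $S$. Let $\varphi>0$ be a small multiple of the first eigenfunction of the Jacobi operator of $S$. For $|u|\leq1$, let $X_u$ be the domain bounded by the normal graph of $u\varphi$, increasing with $u$, with $X_0=X$. We claim that \emph{$X_1$ contains a big set}.

Let $Z=X_1\setminus X_{1/2}$, a connected shell away from $\Gamma$. Take smooth $\phi_1,\phi_2\geq0$ such that $\phi_1$ is $1$ on $Z$ and $0$ near $\Gamma$, while $\phi_2$ is $1$ outside $X_{1/2}$ and $0$ on $X_{1/4}$. By (F2), (F3) and continuity, for every metric near $h$ the number $c(E,F)$ is the area of the perturbation of $\Gamma$. Apply this to $(1+\lambda\phi_1+\eta\phi_2)h$, where $\lambda$ is small and fixed and $\eta\to0$. The surface $\Gamma$ is still minimal, with area at most $\theta+\eta(\theta-|S|)$. So there is a mass continuous path $E_s$ from $E$ to $F$ with
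$$P(E_s)+\lambda P(E_s;Z)+\eta P(E_s;N\setminus X_{1/2})\leq\theta+\eta(\theta-|S|)+\eta^2 .$$
For small $\eta$ this gives
\begin{equation}\label{outer}
P(E_s;N\setminus X_{1/2})\leq\theta-\eta|S|/2\quad\text{for all }s,
\end{equation}
and $P(E_s;Z)\leq C\eta$ whenever $P(E_s)\geq\theta-\eta$.

Only finitely many components of $\{s:P(E_s)>\theta-\eta\}$ reach the level $\theta-\eta/2$. So there is an interval $[s_0,s_1]$ on which $P(E_s)\geq\theta-\eta$, with equality at both ends, such that $E_{s_0}$ and $E_{s_1}$ have different labels. By the isoperimetric inequality in $Z$ and continuity, after possibly taking complements, $|E_s\cap Z|\leq C\eta^{3/2}$ on $[s_0,s_1]$.

Let $G_{s,u}=E_s\setminus X_u$ for $u\in[3/4,1]$. Apply the divergence theorem on $E_s\cap(X_u\setminus X_{1/2})$ to the unit normal field of the foliation, cut off near $\partial X_{1/2}$. It bounds the trace of $E_s$ on $\partial X_u$ by $P(E_s;X_u\setminus X_{1/2})+C\eta^{3/2}$. With (\ref{outer}) we get
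$$P(G_{s,u})\leq\theta-\eta|S|/2+C\eta^{3/2}<\theta .$$
So all the $G_{s,u}$ have the same label. For $s=s_0$ or $s_1$, the coarea formula gives $u$ with
$$P(G_{s,u})+P(E_s\cap X_u)\leq\theta-\eta+C\eta^{3/2}<\theta .$$
If $X_1$ contained no big set, then $E_s\cap X_u$ would be small. By (T2) and (T3), $E_{s_0}$ and $E_{s_1}$ would both have the label of $G_{s,u}$. This proves the claim. By symmetry, $N\setminus X_{-1}$ also contains a big set.

\textbf{Step 3.} Suppose that $S$ is stable. Then $X_u$ is mean convex for $0<u\leq1$, so $P(G\cap X_u)\leq P(G)$ for $G\subset X_1$ and $0\leq u\leq1$. If $G$ is big, then $G\cap X$ is big by (T4). In the same way $N\setminus X$ contains a big set, which is impossible.

So no component of $\Gamma$ is stable, and $\Sigma=\Gamma=S$ is connected of index one. Then $P(X_u)<\theta$ for $u\neq0$. By Step 2, (T2) and (T4), $X_u$ is big for $u>0$ and small for $u<0$.

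Let $B$ be small and open, and suppose that $|\Sigma\cap B|>2P(B)$. For some $u_0>0$ and all $|u|\leq u_0$,
$$P(X_u\setminus B)\leq\theta-|\partial X_u\cap B|+P(B)<\theta-P(B).$$
The set $X_{-u_0}\setminus B$ is small by (T2), so $X_{u_0}\setminus B$ is small by (T4). Then $X_{u_0}\cup B$ is small by (T3), although it contains the big set $X_{u_0}$. This proves (\ref{density}).
\end{proof}

When $\theta=w(h)$ we call $\Sigma$ a \emph{pass} of $h$. Approximating by generic metrics and using (F3) and (\ref{hersch}), we obtain for every metric on $S^3$
\begin{equation}\label{bounds}
\MinA\leq w,\qquad\text{and}\qquad w\leq32\pi/\min R\ \text{ if }R>0 .
\end{equation}

\subsection{Tangles contain thick points}

\begin{prop}\label{thick}
Given $C_0,\theta>0$, there is $v>0$ with the following property. Let $h$ be a metric on $N\cong S^3$ with $R\geq6$ and $\sec\geq-C_0R$, and fix a tangle of order $\theta$. Then there is a $v$-thick point $x$ such that every open set $B\supset B(x,10)$ with $P(B)<\theta/4$ is big.
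\end{prop}

\begin{proof}
Replace $h$ by a nearby generic metric, with $R\geq5$ and $\sec\geq-2C_0R$. Restrict the tangle to order $3\theta/4$, extend it to a maximal one, and take $\Sigma$ from Theorem \ref{minmax}. It has diameter at most $6$ and area at least $3\theta/4$. By (\ref{density}), any point of $\Sigma$ has the second property. It suffices to find a thick point on $\Sigma$, since we can then pass to the limit as the generic metric tends to $h$. Constants below depend only on $C_0$ and $\theta$.

By (\ref{hersch}) and the Gauss equation, $\int_\Sigma\kappa^-\leq C$. Let $D(x,r)$ be an intrinsic ball of $\Sigma$. Let $\ell(x,r)$ be the length of its boundary, and $k(x,r)$ the number of boundary curves. The Fiala--Hartman inequality \cite{ST} states that
$$\ell(x,r)\leq\int_0^r\Big(2\pi\chi(D(x,s))-\int_{D(x,s)}\kappa\Big)ds .$$
Since $\chi\leq2-k$, we get $\ell(x,r)\leq Cr$, $|D(x,r)|\leq Cr^2$ and $\int k(x,s)\,ds\leq C$. Given $r\leq1$, divide $[0,6]$ into intervals of length about $r$, and choose in each a radius $s$ where $k$ is at most its average. The circle of radius $s$ is covered by $k+\ell/r$ balls of radius $r$. It follows that $\Sigma$ is covered by $C/r^2$ balls of radius $r$.

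Call $x$ \emph{good} if $\int_{D(x,r)}\kappa^-\leq Mr^2$ for all $r$. By the Vitali covering lemma, the other points have area at most $C/M$. Fix $M$ so that the good points have area at least $\theta/2$. In polar coordinates around $x$, the Jacobian $J$ satisfies $(rJ'-J)'=-r\kappa J$ up to the cut locus, so $(J/r)'\leq r^{-1}\int_0^r\kappa^-J$. For good $x$, integrating gives
\begin{equation}\label{BG}
\ell(x,s)/s\leq\ell(x,r)/r+Ms^2/2\qquad(r\leq s).
\end{equation}
By the covering bound, for any $r_1\leq1$ there is a good $x$ with $|D(x,r_1)|\geq cr_1^2$, where $c$ does not depend on $r_1$. By the upper area bound, $\ell(x,s)\geq cs$ for some $s\in[c'r_1,r_1]$. Fix $r_1$ with $Mr_1^2\leq c$. Then (\ref{BG}) gives
\begin{equation}\label{lower}
|D(x,r)|\geq cr^2/4\qquad\text{for }r\leq c'r_1 .
\end{equation}

Now let $r\leq1$ with $\sec\geq-r^{-2}$ on $B(x,r)$. Put $\rho=\min(r,r_*)/10$, where $r_*\leq c'r_1$ is small. By volume comparison, each ball $B(y,s)$ with $y\in B(x,2\rho)$ and $s\leq\rho$ has perimeter at most $Cs^2$. It is also covered by a bounded number of balls of radius $s/2$ centered in it. If $r_*$ is small and $B(y,s)$ is big, then one of these balls is big, by (T2) and (T3). Starting from a big $B(x,s)$ and iterating, we would find big balls converging to the empty set, against (T4). So $B(x,s)$ is small for $s\leq\rho$.

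Choose $s\in(\rho/2,\rho)$ with $P(B(x,s))\leq2|B(x,r)|/\rho$. By (\ref{lower}) and (\ref{density}),
$$c\rho^2/16\leq|\Sigma\cap B(x,s)|\leq4|B(x,r)|/\rho .$$
Since $\rho\geq r_*r/10$, the point $x$ is thick.
\end{proof}

\section{The width along the Ricci flow with surgery}\label{sec:flow}

The first lemma adapts the differentiation argument of Marques, Neves and Song \cite{MNS}; compare \cite{Ta}.

\begin{lemma}\label{deriv}
Let $h_s$, $s\in[a,a']$, be a smooth family of metrics on $S^3$. Suppose that for each $\eta>0$, every pass $\Sigma$ of every generic metric sufficiently close to some $h_s$ satisfies
$$\tfrac12\int_\Sigma\tr_\Sigma\partial_sh_s\geq-\beta-\eta .$$
Then $w(h_{a'})\geq w(h_a)-\beta(a'-a)$.
\end{lemma}

\begin{proof}
The transversality argument in the proof of \cite[Lemma 2]{MNS} gives an arbitrarily small smooth perturbation $\hat h_s$ which is nondegenerate for almost every $s$. Fix such an $s$ at which the Lipschitz function $w(\hat h_s)$ is differentiable. Take $s_i\to s$, and generic metrics $h_i$ at distance $o(|s_i-s|)$ from $\hat h_{s_i}$. By (F3), along a subsequence, the passes of $h_i$ are the perturbations of one minimal surface $\Sigma$ of $\hat h_s$. Hence
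$$\frac{d}{ds}w(\hat h_s)=\tfrac12\int_\Sigma\tr_\Sigma\partial_s\hat h_s .$$
The right-hand side is at least $-\beta-2\eta$ if the perturbation is small. Integrate in $s$, and let $\eta$ and the perturbation tend to zero.
\end{proof}

The number of surgeries is not controlled, so we need to know that cutting necks costs exactly nothing.

\begin{lemma}\label{neck}
There are $\delta,C_1>0$ with the following property. Suppose that $(N,h)$, with $N\cong S^3$, contains disjoint $\delta$-necks on which $R\geq C_1/w(h)$. Let $Y$ be the complement of their middle halves. If a closed three-manifold $(N',h')$ contains $Y$ and $h'\geq h$ on $Y$, then $w(h')\geq w(h)$.
\end{lemma}

\begin{proof}
Take $0\leq\chi\leq1$, equal to $1$ on the middle halves and supported in the middle three quarters of the necks. Let $h_s=(1-s\chi)h$ for $0\leq s<1$.

Suppose that $w(h_s)\geq w(h)/2$, and let $\Sigma$ be a pass of a generic metric near $h_s$. The two ends of each neck are unchanged, and $\Sigma$ cannot cross them. So if $\Sigma$ meets the support of $\chi$, it lies in a neck $Z$. The neck is exhausted by product domains of perimeter at most $Cw(h)/C_1$, so it is small by (T4). For large $C_1$ this contradicts (\ref{density}). Thus $\Sigma$ avoids the support of $\chi$. By Lemma \ref{deriv} and continuity, $w(h_s)=w(h)$ for all $s<1$.

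Fix $\theta<w(h)$ close to $w(h)$, and a tangle of order $\theta$ for $h_s$. The $h_s$-perimeter $p$ of $N\setminus Y$ tends to $0$ as $s\to1$. By (T3) and (T4), $N\setminus Y$ is small for $s$ near $1$. For $E\subset N'$ we have $P_{h_s}(E\cap Y)\leq P_{h'}(E)+p$. When $P_{h'}(E)<\theta-2p$, give $E$ the label of $E\cap Y$. Axioms (T2)--(T4) are inherited. Axiom (T1) holds because $N\setminus(E\cap Y)=(Y\setminus E)\cup(N\setminus Y)$ has the same label as $Y\setminus E$. So $w(h')\geq\theta-2p$. Let $s\to1$ and $\theta\to w(h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
The first two statements are Theorem \ref{minmax} and (\ref{bounds}). For the last, scale so that $R_g\geq6$. Under the Ricci flow, $\frac12\tr_\Sigma\partial_tg=-(R-\Ric(n,n))$. By (\ref{hersch}) and Lemma \ref{deriv}, $w+16\pi t$ is nondecreasing on each component between surgeries.

Let $T$ be a surgery time with $w(g(t))\geq\omega$ for $t$ just before $T$, and take $Q$ large compared with $1/\omega$. Apply Lemma \ref{neck} to a component of $M_t$ of largest width. For $N'$ take the disjoint union of $M_T$, with the metric $(1+o(1))g(T)$, and of the capped discarded pieces. By (\ref{bounds}), the latter have width at most $64\pi/Q<\omega$. Letting $t\to T$, we see that $w$ does not jump down at time $T$.
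\end{proof}

\begin{coro}\label{regular}
If $R_g\geq6$ and $\MinA(g)\geq A$, then $\M$ has a $b_0$-regular point at time $A/64\pi$, where $b_0>0$ depends only on $A$.
\end{coro}

\begin{proof}
By Theorem \ref{width}, at that time a component of any fine flow carries a tangle of order $A/2$. By (\ref{HI}) and Proposition \ref{thick} it has a thick point, which is regular by Proposition \ref{perel}. Pass to the limit $\M$, decreasing $b_0$ if necessary.
\end{proof}

\section{Regularity of the initial metric}

In this section $R_g\geq6$, and $K$ is the conjugate heat kernel of a $b$-regular point $(x_0,t_0)$. Note that $b^2\leq t_0\leq1/4$. Constants $C$ depend only on $b$.

\subsection{Estimates for the kernel}

The proof of the last item below is Ledoux's semigroup argument \cite{Le}; compare \cite{HN}.

\begin{lemma}\label{kernel}
There is $\Lambda=\Lambda(b)$ such that the following holds for $t\leq b^2/2$.
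\begin{enumerate}
\item $K\leq\Lambda$.
\item Along any curve $\gamma(t)$ where $K>0$, $\frac{d}{dt}\log K\leq\frac12(R+|\dot\gamma|^2)+\Lambda$.
\item At smooth times, $\int(R+|\nabla\log K|^2)\,d\nu_t\leq\Lambda$.
\item At smooth times, $\nu_t(E)(1-\nu_t(E))\leq2\int_{\partial E}K$ for all sets $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $K$ has mass one, local parabolic estimates bound it on the sides and bottom of $B(x_0,t_0,b/2)\times[t_0-b^2/4,t_0]$. Since $R>0$ and $K$ decays where $R$ is large, the maximum principle gives (1). In particular $f\geq-C$. Combining (\ref{harnack}) with the conjugate heat equation gives
$$\partial_t\log K\leq\tfrac12(R-|\nabla f|^2)+(3-f)/2\tau,$$
which implies (2). Integrating (\ref{harnack}) against $\nu_t$ gives (3).

For (4), let $u_0:\M_t\to[0,1]$ be smooth. By exhaustion, there is a solution $0\leq u\leq1$ of the heat equation at times $s\geq t$ with initial value $u_0$. Local estimates in canonical neighborhoods bound its derivatives by powers of $R$. Since $\Box|\nabla u|^2=-2|\nabla^2u|^2$, both $2(s-t)|\nabla u|^2+u^2$ and $(|\nabla u|^2+\eta)^{1/2}$ are subsolutions. By (\ref{dual}),
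$$|\nabla u|\leq(2(s-t))^{-1/2},\qquad\int|\nabla u|\,d\nu_s\leq\int|\nabla u_0|\,d\nu_t .$$
Let $m=\int u_0\,d\nu_t=u(x_0,t_0)$. As $\Box(u(1-u))=2|\nabla u|^2$, (\ref{dual}) gives
$$m(1-m)\leq\int u_0(1-u_0)\,d\nu_t+2\sqrt{2t_0}\int|\nabla u_0|\,d\nu_t .$$
Let $u_0$ tend to the characteristic function of $E$.
\end{proof}

By (4), at a smooth time $\nu_t$ is carried by a single component $N_t$ of $\M_t$, on which $K>0$. Put $\theta=1/(32\Lambda)$. A set of perimeter less than $\theta$ has measure less than $1/10$ or more than $9/10$. Calling it small in the first case defines a tangle of order $\theta$ on $N_t$, the \emph{tangle of $\nu_t$}.

\subsection{Going back to time zero}

We first bound the Ricci tensor by the scalar curvature, in the spirit of \cite{Wa}.

\begin{lemma}\label{ricci}
On $\M$ we have $|\Ric|\leq C(t^{-3/4}+t^{-1/4}R)$.
\end{lemma}

\begin{proof}
Where $tR\geq1$, (\ref{HI}) gives $|\Ric|\leq CR$. The region $\{tR\leq1\}$ is compact, and there $|\Rm|\leq C/t$. So in this region
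$$\Box(t|\Ric|^2-C'R)\leq(1+C-2C')|\Ric|^2<0$$
for large $C'$. The function $t|\Ric|^2-C'R$ is negative where $t=0$ or $tR=1$, hence on the whole region. Therefore $|\Ric|\leq C(R+\sqrt{R/t})$ everywhere. Finally, $\sqrt{R/t}\leq t^{-3/4}+t^{-1/4}R$.
\end{proof}

From now on we identify points on the same worldline, and write $K_s=K(\cdot,s)$.

\begin{prop}\label{back}
Let $t$ be a smooth time, small depending on $b$, and let $\sigma=Ct^{1/16}$. There is a smooth compact domain $G\subset N_t$ whose worldlines exist on $[0,t]$, such that
$$\nu_t(N_t\setminus G)+\int_{\partial G}K_t\leq\sigma,$$
and on $G$
$$e^{-\sigma}g\leq g(t)\leq e^\sigma g,\qquad\int_0^tR\,ds\leq\sigma,\qquad K_0\geq(1-\sigma)K_t .$$
\end{prop}

\begin{proof}
We have $\Box R=2|\Ric|^2\geq\frac23R^2$ and $\Box R^{3/4}\geq\frac3{16}R^{-5/4}|\nabla R|^2$. So (\ref{dual}) and Lemma \ref{kernel}(3) give
\begin{equation}\label{energy}
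\sup_{s\leq t}\int R\,d\nu_s+\int_0^t\!\!\int\big(R^2+R^{-5/4}|\nabla R|^2\big)\,d\nu_s\,ds\leq C .
\end{equation}
Write $s^{-1/2}R^{5/4}=(R^2)^{1/4}(s^{-2/3}R)^{3/4}$. By H\"older's inequality, its integral against $d\nu_s\,ds$ is at most $Ct^{1/4}$. By Cauchy--Schwarz,
\begin{equation}\label{gradR}
\int_0^t\!\!\int s^{-1/4}|\nabla R|\,d\nu_s\,ds\leq Ct^{1/8}.
\end{equation}

For $y\in N_t$, let
$$F(y)=\int_0^ts^{-1/4}R(y,s)\,ds ,$$
where the integral runs over the times at which the worldline of $y$ exists. If the worldline does not reach time $0$, then $R\to\infty$ along it, and $|\partial_sR|\leq CR^2$ forces $F(y)=\infty$. So $F$ is smooth on the open set where it is finite, and its sublevel sets are compact.

Consider a piece of worldline over $[s,t]$ on which the integral defining $F$ is at most $\eta\leq1$. By Lemma \ref{ricci}, the metrics $g(s)$ and $g(t)$ agree there up to a factor $e^{C(t^{1/4}+\eta)}$. By Lemma \ref{kernel}(2), $K_s\geq e^{-\eta-\Lambda t}K_t$. Also $dV_{g(s)}\geq dV_{g(t)}$, because $R>0$. Hence $d\nu_t\leq C\,d\nu_s$ along such pieces.

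Differentiating $F$ and using (\ref{gradR}), we get
$$\int_{\{F\leq1\}}|\nabla F|\,d\nu_t\leq Ct^{1/8}.$$
If $F(y)\geq\eta$, follow the worldline of $y$ backward until the integral reaches $\eta$. With (\ref{energy}) this gives
$$\eta\,\nu_t(\{F\geq\eta\})\leq C\int_0^t\!\!\int s^{-1/4}R\,d\nu_s\,ds\leq Ct^{3/4}.$$
Take $\eta=t^{1/16}$. By the coarea formula, there is a regular value $\eta'\in(\eta,2\eta)$ with $\int_{\{F=\eta'\}}K_t\leq Ct^{1/16}$. The domain $G=\{F\leq\eta'\}$ has the required properties.
\end{proof}

No non-collapsing was used in this proof. So we may fix $t$ first and remove the collapsed part afterwards.

\begin{prop}\label{omega}
Suppose that $\operatorname{vol}(g)\leq V$, and let $\epsilon>0$. There are $t_1,c,L>0$, depending only on $b,V,\epsilon$, such that for every smooth time $t\in(0,t_1]$ the following holds. There are a $v$-thick point $x\in N_t$, a big set $B\subset B(x,t,L)$ with $P(B)\leq\epsilon$, and a compact piecewise smooth domain $\Omega\subset G\cap B$. On $\Omega$ we have $K_t\geq c$, and all points of $\Omega$ are $b_1$-regular at time $t$. Moreover $\nu_t(\Omega)\geq1-\epsilon$, and at time $0$
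$$\nu_0(S^3\setminus\Omega)+\int_{\partial\Omega}K_0\leq\epsilon .$$
The constants $v,b_1>0$ depend only on $b,V,\epsilon$ and a lower bound for $t$.
\end{prop}

\begin{proof}
We choose $c$ small, then $t_1$ small, then $L$ large, then $\mu$ large. By (\ref{HI}), Proposition \ref{thick} applies to the tangle of $\nu_t$ and gives the point $x$. A suitable sublevel set $B$ of a smoothing of the distance from $x$ satisfies $B(x,t,10)\subset B\subset B(x,t,L)$ and $P(B)\leq CV/L$. So $B$ is big, and $\nu_t(N_t\setminus B)\leq CV/L$ by Lemma \ref{kernel}(4). Set
$$\Omega=G\cap\bar B\cap\{K_t\geq c'\}\cap\{R\leq\mu'\},$$
with $c'\in(c,2c)$ and $\mu'\in(\mu,2\mu)$ chosen below so that the boundaries are transverse; we include $\partial B$ in $B$ from now on. By Proposition \ref{perel}, the points of $\Omega$ are uniformly regular. By Lemma \ref{kernel}(3),
$$\nu_t(N_t\setminus\Omega)\leq\sigma+CV/L+2cV+C/\mu .$$
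Also $\nu_0(\Omega)\geq(1-\sigma)\nu_t(\Omega)$.

It remains to estimate the four parts of $\partial\Omega$. We may measure areas at time $t$, since the two metrics are comparable on $G$. Recall that $K_0\leq\Lambda$. The part in $\partial G$ has area at most $\sigma/c$, and the part in $\partial B$ has area at most $CV/L$. On $B\cap\{R\geq\mu\}$ we have $|\nabla R|\leq CR^{3/2}$, by Proposition \ref{perel}. By the coarea formula, for suitable $\mu'$ the part in $\{R=\mu'\}$ has area at most
$$C\mu^{1/2}\,|\{R\geq\mu,\ K_t\geq c\}|\leq C\mu^{-1/2}/c .$$

For the last part, note that $K_0\geq(1-\sigma)K_t$ on $G$, while $\int_GK_0\,dV_{g(t)}\leq1$ and $\int_GK_t\,dV_{g(t)}\geq1-\sigma$. So $\int_G|K_0-K_t|\,dV_{g(t)}\leq3\sigma$. On $Y=G\cap\{c\leq K_t\leq2c\}$ this gives $\int_YK_0^2\leq8c^2V+6\Lambda\sigma$. For suitable $c'$, the coarea formula and Lemma \ref{kernel}(3) give
$$\int_{G\cap\{K_t=c'\}}K_0\leq\frac Cc\int_YK_0|\nabla K_t|\leq C\Big(\frac1c\int_YK_0^2\Big)^{1/2}\leq C(cV+\sigma/c)^{1/2}.$$
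With the stated order of choices, all these terms are as small as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, items (1) and (2)]
Take the regular point of Corollary \ref{regular}. Lemma \ref{kernel} at time $0$ gives the bounds on $K$ and item (1). For item (2), apply Propositions \ref{back} and \ref{omega} at a smooth time $t\in[t_1/2,t_1]$, where $t_1\leq\epsilon$ is so small that $\sigma\leq\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Apply item (2) with $\epsilon/4$, where we may assume $\epsilon\leq1$. On the $b/2$-neighborhood of $\Omega$ in $\M_t$, Shi's estimates bound all derivatives of the curvature. The injectivity radius is bounded below there, the volume is at most $V$, and $R\geq6$. By the local Cheeger--Gromov compactness theorem, every sequence of such neighborhoods has a subsequence which converges smoothly on the $b/4$-neighborhoods. So finitely many of them contain an almost isometric copy of every $(\Omega,g(t))$.
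\end{proof}

\begin{remark}\label{hooks}
Let $g\in\mathcal P(A,V)$ and $P(E)<\min(A,\theta)$. By Lemma \ref{descent}, $E$ can be deformed to a local minimizer with an arbitrarily small increase of perimeter. Since $\MinA\geq A$, this minimizer is $\varnothing$ or $S^3$. By (T4), it is $\varnothing$ exactly when $\nu(E)<1/2$, and in that case $\nu(E)\leq4\Lambda P(E)$. So the tangle of $\nu$ can be read off from $g$ without the Ricci flow.
\end{remark}

\section{Stable spheres and uniqueness of the regular part}

Let $\nu_t$ and $\nu'_t$ be the kernel measures of two regular points. Let $T$, $\Lambda$ and $\theta=1/(32\Lambda)$ be such that Lemma \ref{kernel} holds for both on $[0,T]$. For a smooth time $t\leq T$, say that $E\subset\M_t$ \emph{separates} if $\nu_t(E)>1/2>\nu'_t(E)$. Let $m(t)$ be the infimum of the perimeters of separating sets.

\begin{prop}\label{cut}
If $m(t)+8\pi t<\theta$, then $(S^3,g)$ contains a stable minimal sphere of area at most $m(t)+8\pi t$.
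\end{prop}

\begin{proof}
In this proof constants may depend on $g$, and all times are smooth. We begin with two observations.

First, suppose that $m(s)<\theta$ and that both measures are carried by one component of $\M_s$. Then $m(s)$ is attained by a local minimizer $E$, by (T4). If every component of $\partial E$ had the same small side in both tangles, then $E$ would have the same label in both, by (T2) and (T3). So a side of some component separates. By minimality, $\partial E$ is connected. It is therefore a stable minimal sphere.

Second, the kernels decay faster than any power of $R$. So for large $Q_0$, uniformly in $s$, some level set of $R$ between $Q_0/2$ and $Q_0$ has tiny weighted area. By Lemma \ref{kernel}(4), for $Q\geq Q_0$ one component $W_s(Q)$ of $\{R\leq Q\}$ has $\nu_s$-measure more than $0.99$. Define $W'_s(Q)$ in the same way. We claim that for $Q\gg Q_0$,
\begin{equation}\label{apart}
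W_s(Q)\neq W'_s(Q)\quad\Longrightarrow\quad m(s)\leq C/Q .
\end{equation}
This is clear if the two sets lie in different components of $\M_s$. Otherwise a minimizing segment from $W_s(Q_0)$ to $W'_s(Q_0)$ passes through a point with $R>Q$. By (N), the central sphere of a neck at that point separates the two sets.

Fix a small $\eta>0$, and take $Q$ with $2C/Q\leq\eta$. Let $s'<s$ be so close, depending on $\eta$, that worldlines through $\{R\leq Q_1\}$ exist on $[s',s]$ and the curvature and the measures change very little along them. Here $Q_1\gg Q$. Assuming $m(s)<\theta$, we show that
\begin{equation}\label{step}
m(s')\leq\max\big(\eta,\ m(s)+(8\pi+\eta)(s-s')\big).
\end{equation}

If $W_s(Q)\neq W'_s(Q)$, then $W_{s'}(Q/2)\neq W'_{s'}(Q/2)$, as we see by flowing these sets forward. So $m(s')\leq\eta$ by (\ref{apart}).

If $W_s(Q)=W'_s(Q)$, then the stable sphere $S$ realizing $m(s)$ meets this set. It cannot cross a neck, so it cannot reach a point with $R\geq Q_1/2$: it would be confined to the canonical neighborhood of that point. Thus $S$ lies inside $W_s(Q_1)$ and cuts it into two connected pieces, each carrying most of one measure. Flow these pieces back to time $s'$. They lie in one component of $\M_{s'}$, which is a three-sphere, so they are on opposite sides of $S$. Hence a side of $S$ still separates. Since $\int_S(R-\Ric(n,n))\leq8\pi$ at time $s$, the area of $S$ at time $s'$ is at most $m(s)+8\pi(s-s')+C(s-s')^2$. This proves (\ref{step}).

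Apply (\ref{step}) along a fine partition of $[0,t]$ by smooth times, and let $\eta\to0$. We obtain $m(0)\leq m(t)+8\pi t$. The first observation at time $0$ gives the stable sphere.
\end{proof}

Theorem \ref{stable} is the case $m(t)=0$.

\begin{proof}[Proof of Theorem \ref{main}, item (3)]
Let $\theta_1=\min(A,\theta)/2$. Since $\MinA\geq A$, Proposition \ref{cut} gives $m(t)\geq\theta_1$ at all smooth times $t\leq\min(T,\theta_1/8\pi)$. We may assume $\epsilon<\min(\theta_1,1/4)$.

Apply Proposition \ref{omega} to both kernels, at one smooth time $t$ which is small but bounded below in terms of $A,V,b',\epsilon$. We obtain $x,B,\Omega$ and $x',B',\Omega'$. As $P(B)<\theta_1$, the set $B$ does not separate, so $\nu'_t(B)>1/2$. Hence $B$ meets $B'$, and $\Omega\cup\Omega'$ lies within bounded distance of $x$.

Let $b_1$ be a regularity scale for both domains. Each is covered by a bounded number $k$ of balls of radius $b_1/2$ centered in it. So there is $y\in\Omega$ with $\nu_t(B(y,b_1))\geq1/2k$. Let $\Omega''$ be the set of $y'\in\Omega'$ with $\nu'_t(B(y',b_1))\geq\epsilon/k$. Then $\nu'_t(\Omega'')\geq1-2\epsilon$.

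Take a minimizing segment from $y$ to a point $y'\in\Omega''$, and suppose that it contains a point with $R\geq\mu$, where $\mu$ is large. By Proposition \ref{perel} and (N), a sphere of area at most $C/\mu$ separates $B(y,b_1)$ from $B(y',b_1)$. By Lemma \ref{kernel}(4), the side containing $y$ is big for $\nu_t$, and the other side is big for $\nu'_t$. This contradicts $m(t)\geq\theta_1$.

So $R$ is bounded on the segment, and its points are uniformly regular by Proposition \ref{perel}. Consider the curve which starts at $(y,t)$, runs along the segment backward in time for a definite short time, and then follows the worldline of $y'$ to time $0$. Along it $\int(R+|\dot\gamma|^2)$ is bounded, by Proposition \ref{back} for the second part. Since $K_t(y)\geq c$, Lemma \ref{kernel}(2) bounds $K_0(y')$ from below. Finally, $\nu'_0(\Omega'')\geq1-3\epsilon$ by Proposition \ref{back}. After renaming $\epsilon$, this is the first statement.

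Now let $B(p,r)$ be a ball as in the second statement. Pseudolocality for singular flows \cite[\S6]{Lai} and Chen's local curvature estimate \cite{Ch} give $b'=b'(r)$ such that $(p,b'^2)$ is $b'$-regular. Its measure $\nu'$ has bounded density and gives definite mass to $B(p,r)$. By the first statement, $K$ is bounded below on a subset of $B(p,r)$ of definite volume.
\end{proof}

Uniform positivity of $R$ was essential in only one place: it bounds the diameter of the min-max surface in Proposition \ref{thick}. It would be interesting to replace it by $R\geq0$, and to describe the region where $K$ is very small.

\end{document}
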